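\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}^d}
\newcommand{\R}{\mathbb{R}^d}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\An}{\mathcal{A}_n}
\newcommand{\e}{\varepsilon}
\newcommand{\hd}{\operatorname{hd}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title{A strong form of the Wulff theorem for supercritical percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A large finite cluster of supercritical Bernoulli percolation on $\Z$, $d\geq 3$, is shown to converge to the Wulff crystal in the Hausdorff distance, with deviation probabilities of the sharp exponential order. The proof pairs the known $L^1$ convergence with uniform density estimates for the finite cluster and for the infinite one.
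\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Wulff theorem and stability}
For $d\geq3$, consider bond percolation on $\Z$, in which the nearest-neighbor edges are open independently with probability $p$. We fix $p_c<p<1$. Almost surely there is a unique infinite open cluster $\II$, and $\theta=\PP(0\in\II)>0$. We denote the open cluster of $x$ by $\CC(x)$ and set $\CC=\CC(0)$. Distances and diameters refer to the supremum norm $\|\cdot\|$, and $B(x,R)=\{y\in\Z:\|y-x\|\leq R\}$. We write $|\cdot|$ for cardinality or Lebesgue measure. See \cite{Gr} for background.

Our subject is the shape of $\CC$ when it is large but finite, that is, under the measure
$$
\PP_n=\PP(\,\cdot\mid\An),\qquad \An=\{n^d\leq|\CC|<\infty\}.
$$
This shape solves an anisotropic isoperimetric problem. The model has a \emph{surface tension} $\tau$, which is a norm on $\R$ giving the exponential cost per unit area of a closed interface with normal $\nu$. The \emph{Wulff crystal} $W$ is the dilate of volume $1/\theta$ of the convex body
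$$
\{x\in\R: x\cdot\nu\leq\tau(\nu)\ \text{ for all }\nu\}.
$$

In the plane, the Wulff construction was justified by Alexander, Chayes and Chayes \cite{ACC} for percolation and by Dobrushin, Koteck\'y and Shlosman \cite{DKS} for the Ising model; see also \cite{IS}. These results locate the boundary of the droplet in the Hausdorff distance. In higher dimensions the construction is due to Cerf \cite{C00,C06} for percolation, and to Bodineau \cite{Bod} and Cerf and Pisztora \cite{CP} for the Ising model; see the survey \cite{BIV}. Here the convergence is in $L^1$. Let
$$
\lambda_n=\lceil(\log n)^{3/2}\rceil,\qquad \CC_n=\{y\in\R:\dist(ny,\CC)\leq\lambda_n\}.
$$
Cerf's theorem (\cite{C00} for $d=3$, \cite{C06} in general) states that for every $\delta>0$,
\begin{equation}\label{cerf}
\limsup_{n\to\infty}\frac1{n^{d-1}}\log\PP_n\Big(\inf_{a\in\R}|\CC_n\,\Delta\,(W+a)|\geq\delta\Big)<0 .
\end{equation}

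The estimate \eqref{cerf} does not exclude long thin filaments, either of $\CC$ outside the crystal or of $\II$ inside it. A filament of length $n$ costs a factor $e^{-Cn}$, which cannot be seen on the scale $e^{-n^{d-1}}$ of the large deviation theory. For the same reason, the general tail bounds give only $\diam\CC=O(n^{d-1})$. To the best of our knowledge, it has remained open whether $\CC/n$ converges to the crystal in the Hausdorff distance when $d\geq3$.

The deterministic problem has a parallel history. Figalli, Maggi and Pratelli \cite{FMP} proved that the deficit in the Wulff inequality controls the $L^1$ distance to the Wulff shape. Following the isotropic result of Fusco and Julin \cite{FJ}, Neumayer \cite{N} strengthened this to a bound on the oscillation of the boundary, for an arbitrary surface tension. Her argument takes the $L^1$ theorem as given and upgrades it by means of uniform density estimates, which require no regularity of the surface tension. That feature suits percolation, where the regularity of $\tau$ is poorly understood.

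\subsection{Statements of the main theorems}
In this paper we carry out such an upgrade for the random cluster. Let $\hd$ denote the Hausdorff distance, and set
$$
W^-_\e=\{y\in\R:\dist(y,\R\setminus W)\geq\e\}.
$$
Unless stated otherwise, $c$ and $C$ are positive constants depending only on $d$ and $p$.

\begin{theorem}\label{main}
Let $d\geq3$, $p_c<p<1$ and $0<\e<1$. For all sufficiently large $n$, with $\PP_n$-probability at least $1-e^{-c\e n}$ there is $a\in\R$ such that
\begin{equation}\label{conclusion}
\hd\Big(\frac{\CC}{n},\,W+a\Big)\leq\e\qquad\text{and}\qquad\frac{\II}{n}\cap(W^-_\e+a)=\emptyset .
\end{equation}
The order of the exponent is sharp: for all sufficiently large $n$,
\begin{equation}\label{sharp}
\PP_n\Big(\inf_{a\in\R}\hd\Big(\frac{\CC}{n},\,W+a\Big)>\e\Big)\geq e^{-C\e n}.
\end{equation}
\end{theorem}

In particular, $\diam(\CC)/n\to\diam W$ in probability. Deviations in the Hausdorff distance thus occur at speed $n$ in every dimension, in contrast with the speed $n^{d-1}$ in \eqref{cerf}.

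The main ingredient is the following density estimate. It excludes filaments down to a polylogarithmic scale, and its proof does not use \eqref{cerf}.

\begin{theorem}\label{density}
There is $c_0=c_0(d,p)>0$ such that the following holds for all sufficiently large $n$. If $X$ is either $\CC$ or $\II$, $x\in\Z$, and $(\log n)^{4d}\leq R\leq n$, then
$$
\PP_n\big(x\in X,\ |X\cap B(x,R)|\leq c_0R^d\big)\leq e^{-cR}.
$$
\end{theorem}

Theorem~\ref{main} also determines the size of all the other clusters away from the surface of the crystal.

\begin{corollary}\label{others}
Let $0<\e<1$. With $\PP_n$-probability tending to one, there is $a\in\R$ satisfying \eqref{conclusion} with the following further property. Every finite cluster $D\neq\CC$ that meets $B(0,n^2)$ either has diameter at most $C\log n$ or lies within distance $\e n$ of $n(\partial W+a)$.
\end{corollary}

Theorem~\ref{main} gives information on normals as well. Up to translation, the convex hull of $\CC/n$ converges to $W$, so its Wulff deficit tends to zero in probability. By \cite[Theorem 1.1]{N}, so does its oscillation index.

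We obtain no rate at which $\e$ may tend to zero with $n$, because \eqref{cerf} provides none. We do not expect the scale $(\log n)^{4d}$ to be optimal. The proofs use the independence of the edges, and we make no claim about the Ising model.

\subsection{Discussion of the proofs}
In \cite[Section 3]{N}, the volume constraint is replaced by a penalization, and a minimizer is compared with the set obtained by removing a ball. This gives density estimates, which turn $L^1$ closeness into Hausdorff closeness \cite[Lemmas 3.3 and 3.4]{N}. These steps have classical roots; see also \cite{FM}. The particular difficulty in \cite{N} is a term in the penalized functional that scales like the surface energy. It is absorbed there because its coefficient is small.

Our argument has a similar structure, with $-\log\PP$ as the energy. Put
$$
\alpha=\frac{d-1}{d}.
$$
The penalization is supplied by the concatenation inequality of Kunz and Souillard \cite{KS}. It shows that lowering the volume constraint by $v$ raises the probability by a factor of at most $e^{Cv^\alpha}$. This term again scales like a surface energy, but its coefficient is large. Removing a part of the cluster of volume $v$ is only guaranteed to gain $e^{-cv^\alpha}$, so the usual comparison fails.

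We therefore remove many parts at once. Removing $m$ parts of volume $u$ gains $e^{-cmu^\alpha}$, whereas restoring their volume in one piece costs only $e^{C(mu)^\alpha}$. This is the strict subadditivity familiar from concentration-compactness \cite{L}. Lemma~\ref{selection} shows that a cluster of low density always contains a suitable family of parts, lying in concentric shells.

The removal disconnects the cluster. We glue the long remaining pieces back together, at a polynomial cost for each, and we bound their number by means of the block estimates of \cite{P,PP}. For the infinite cluster no gluing is needed. Once it has been walled off from the shells, the event $\An$ becomes increasing inside them.

Section~\ref{prelim} collects the estimates on finite clusters and on $\PP_n$ that we need. Theorem~\ref{density} is proved in Section~\ref{secdensity}, Theorem~\ref{main} in Section~\ref{sechausdorff}, and Corollary~\ref{others} in Section~\ref{secothers}.

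\section{Preliminaries}\label{prelim}
For $S\subset\Z$, an \emph{$S$-cluster} is a connected component of the graph whose vertex set is $S$ and whose edges are the open edges with both endpoints in $S$. Two disjoint sets are \emph{adjacent} if a lattice edge, open or closed, joins them.

\subsection{Finite clusters}
Let
$$
q(V)=\PP(|\CC|=V),\qquad \pi(V)=\PP(V\leq|\CC|<\infty),
$$
so that $\PP(\An)=\pi(n^d)$. We use three classical facts, valid for all integers $V,V'\geq1$ and all $t\geq1$:
\begin{gather}
e^{-CV^\alpha}\leq q(V)\leq e^{-cV^\alpha},\label{volume}\\
\PP(|\CC|<\infty,\ \diam\CC\geq t)\leq Ce^{-ct},\label{radius}\\
\frac{q(V+V')}{V+V'}\geq p\,\frac{q(V)}{V}\,\frac{q(V')}{V'}.\label{concat}
\end{gather}
The bounds \eqref{volume} are due to \cite{ADS} and \cite{KZ}, and \eqref{radius} to \cite{CCN}. The upper bounds hold for all $p>p_c$ by \cite{GM}. Inequality \eqref{concat} is from \cite{KS}. Proofs of all three can be found in \cite[Chapters 6 and 8]{Gr}.

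By \eqref{volume}, and since $(d+1)\alpha>d-1$, for large $n$ we have
\begin{equation}\label{apriori}
\PP_n(|\CC|>n^{d+1})\leq e^{-n^{d-1}}.
\end{equation}
By \eqref{concat} and \eqref{volume}, $q(V+v)\geq e^{-Cv^\alpha}q(V)$ for integers $V,v\geq1$. Summing over $V\geq n^d-v$ gives the penalization inequality
\begin{equation}\label{penal}
\pi(n^d-v)\leq e^{Cv^\alpha}\pi(n^d).
\end{equation}

The next lemma extends \eqref{concat} to clusters that may share part of their boundaries.

\begin{lemma}\label{merge}
For all sites $x_1,\dots,x_j$ and all integers $V\geq1$,
$$
\PP\big(|\CC(x_1)\cup\dots\cup\CC(x_j)|=V\big)\leq(CV)^{3j}q(V).
$$
\end{lemma}

\begin{proof}
Fix a possible value $U$ of the union, with $|U|=V$. Let $E_U$ be the event that the union equals $U$. Let $U_1,\dots,U_h$ be the components of $U$ in the lattice, and let $E_U'$ be the event that each $U_i$ is an open cluster.

A configuration in $E_U$ is turned into one in $E_U'$ by opening fewer than $j$ edges inside $U$. There are at most $(dV+1)^j$ such sets of edges, so
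$$
\PP(E_U)\leq\Big(\frac{dV+1}{p}\Big)^j\,\PP(E_U').
$$
The sets $U_i$ are pairwise non-adjacent. Hence $\PP(E'_U)=\prod_i\PP(U_i\text{ is an open cluster})$.

Each $U_i$ contains one of the sites $x_1,\dots,x_j$. To sum over $U$, we choose one such site for each component, in at most $2^j$ ways, and the sizes $V_1,\dots,V_h$ of the components, in at most $V^j$ ways. Each choice contributes at most $\prod_iq(V_i)$. By \eqref{concat}, this product is at most $V^jp^{-j}q(V)$.
\end{proof}

\begin{definition}\label{type}
Fix a ball $B(x,R)$ and a set $S\subset\Z$. A finite set $U\subset S$ has \emph{type $(j,V,b)$ in $S$} if
\begin{itemize}
\item $U$ is a union of $j$ distinct $S$-clusters, each of which meets $B(x,R)$;
\item $|U|=V$;
\item at most $b$ lattice edges join $U$ to $\Z\setminus S$.
\end{itemize}
It has \emph{type $(j,V,b,t)$} if, in addition, one of these $S$-clusters has diameter at least $t$.
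\end{definition}

Whether a given set $U$ has a given type depends only on the edges that lie in $S$ and have an endpoint in $U$.

\begin{lemma}\label{pieces}
Let $n\geq2$, $1\leq R\leq n$, $j\geq1$ and $V\leq n^{d+1}$. The expected number of sets of type $(j,V,b)$ in $S$ is at most
$$
e^{Cb}\,n^{Cj}\,q(V).
$$
For $t\geq1$, the expected number of sets of type $(j,V,b,t)$ in $S$ is at most
$$
e^{Cb}\,n^{Cj}\,e^{-c(V^\alpha+t)}.
$$
\end{lemma}

\begin{proof}
Such a set is determined by one site of $B(x,R)$ in each of its $S$-clusters. There are at most $n^{Cj}$ choices of these sites $x_1,\dots,x_j$.

Fix a choice, and condition on edges in $S$ for which the $S$-clusters of $x_1,\dots,x_j$ form a set $U$ of the given type. With conditional probability at least $(1-p)^b$, all edges from $U$ to $\Z\setminus S$ are closed. The $S$-clusters of the $x_i$ are then open clusters of $\Z$, and Lemma~\ref{merge} gives the first bound.

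For type $(j,V,b,t)$, we may also use \eqref{radius} in place of Lemma~\ref{merge}. The second bound follows from \eqref{volume} by taking the geometric mean of the two estimates.
\end{proof}

\subsection{Blocks}\label{blocks}
Given $x\in\Z$ and a large integer $R$, let $K$ be the least odd integer with $K\geq(\log R)^2$. The \emph{blocks} associated with $(x,R)$ are the cubes $B(x+Kz,(K-1)/2)$, $z\in\Z$, which tile $\Z$. The \emph{enlargement} $Q^+$ of a block $Q$ is the concentric cube made of $3^d$ blocks.

We call $Q$ \emph{good} if there is exactly one $Q^+$-cluster of diameter at least $K/2$, and this cluster meets each of the $3^d$ blocks in $Q^+$. Otherwise $Q$ is \emph{bad}. By \cite{P,PP} (see also \cite[Section 7.4]{Gr}),
\begin{equation}\label{bad}
\PP(Q\text{ is bad})\leq Ce^{-cK}.
\end{equation}

\subsection{Properties of $\PP_n$}
Inside a ball, the conditioning changes probabilities by at most a factor of surface order.

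\begin{lemma}\label{local}
Let $R\geq1$ be an integer, and let $F$ be an event depending only on the edges in $B(x,R)$. Then
$$
\PP_n(F)\leq e^{CR^{d-1}}\PP(F).
$$
\end{lemma}

\begin{proof}
Let $B'=B(x,R+1)$ and $\Sigma=B'\setminus B(x,R)$. The event $\An\cap\{\CC\cap B'=\emptyset\}$ is independent of $F$. It therefore contributes at most $\PP(F)\pi(n^d)$ to $\PP(F\cap\An)$.

For a set $T$ of sites outside $B'$ and adjacent to $B'$, let $U_T$ be the union of the $(\Z\setminus B')$-clusters of the sites of $T$. Let $E_T$ be the event that
\begin{itemize}
\item $U_T$ is finite and $|U_T|\geq n^d-|B'|$;
\item the only sites of $U_T$ adjacent to $B'$ are those of $T$.
\end{itemize}
If $\An$ occurs and $\CC$ meets $B'$, then $E_T$ occurs for the set $T$ of all sites of $\CC\setminus B'$ adjacent to $B'$. There are at most $e^{CR^{d-1}}$ sets $T$, and each $E_T$ is independent of $F$.

Now require that every edge with an endpoint in $\Sigma$ be open if its other endpoint is in $\Sigma\cup T$, and closed otherwise. This requirement is independent of $E_T$ and has probability at least $e^{-CR^{d-1}}$. Together with $E_T$, it makes $\Sigma\cup U_T$ a finite open cluster. By translation invariance and \eqref{penal},
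$$
\PP(E_T)\leq e^{CR^{d-1}}\pi(n^d-|B'|)\leq e^{C'R^{d-1}}\pi(n^d).
$$
Summing over $T$ completes the proof.
\end{proof}

\begin{lemma}\label{fewbad}
Let $R$ be sufficiently large, and consider the blocks associated with $(x,R)$. With $\PP_n$-probability at least $1-e^{-R^{d-1}}$, at most $R^{d-1}$ blocks $Q$ with $Q^+\subset B(x,R)$ are bad.
\end{lemma}

\begin{proof}
Among any $R^{d-1}$ blocks there are $h=\lceil3^{-d}R^{d-1}\rceil$ with disjoint enlargements. By \eqref{bad}, the exceptional event has $\PP$-probability at most
$$
\big((2R+1)^dCe^{-cK}\big)^h\leq e^{-c'KR^{d-1}}.
$$
Since $K\to\infty$ as $R\to\infty$, the claim follows from Lemma~\ref{local}.
\end{proof}

\section{Density estimates for the two large clusters}\label{secdensity}
This section contains the proof of Theorem~\ref{density}. We first give the deterministic lemma that selects the shells to be removed. If $J$ is an interval of $\ell$ consecutive integers, $J^*$ denotes the interval of $7\ell$ consecutive integers with $J$ in the middle. For a function $k$ on the integers, we write $k(J)=\sum_{r\in J}k(r)$.

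\begin{lemma}\label{selection}
For every $\eta\in(0,1)$ there are $c_1,c_2\in(0,1)$ and $R_0$, depending only on $d$ and $\eta$, with the following property. Let $R\geq R_0$ be a power of two, and let $k:\{1,\dots,R\}\to[0,\infty)$ have total sum at most $c_1R^d$. Then there are an integer $\ell\geq R^{1-1/(2d)}$ and intervals $J_1,\dots,J_m$ of $\ell$ integers each, such that $J_1^*,\dots,J_m^*$ are disjoint subsets of $\{1,\dots,R\}$ and the quantities
\begin{equation}\label{Gv}
G=\sum_{i=1}^m\big(k(J_i)^\alpha+\ell\big),\qquad v=\sum_{i=1}^mk(J_i^*)
\end{equation}
satisfy
\begin{equation}\label{selected}
G\geq c_2R,\qquad v^\alpha\leq\eta G,\qquad\frac v\ell\leq\eta G.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Lambda=2^{4d^2+1}$, and define $\delta$ by $10\delta^\alpha=\eta$. We will choose a large integer $s_0$, then a small $c_1$, and then a large $R_0$.

The dyadic intervals of level $s$ divide $\{1,\dots,R\}$ into $2^s$ intervals of length $\ell_s=2^{-s}R$. For $s\geq s_0$, put
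$$
u_s=c_1R^d\Lambda^{-(s-s_0)},
$$
and call an interval $J$ of level $s$ \emph{heavy} if $k(J)>u_s$. No interval of level $s_0$ is heavy. Call a heavy interval $J$ of level $s>s_0$ \emph{fresh} if $J^*$ meets no heavy interval of level $s-1$.

Let $s_1\geq s_0$ be the first level at which
\begin{equation}\label{stop}
2^su_s\leq\delta R^{1/\alpha}.
\end{equation}
The left side is divided by $2^{4d^2}$ at each level. Hence $2^{s_1}\leq2^{s_0+1}R^{1/(4d)}$ for large $R$, and so $\ell_s\geq R^{1-1/(2d)}$ for all $s\leq s_1$. Let $\kappa_s=2^{s(1-1/(2d))}$.

\medskip
\noindent\textit{Case 1: Some level $s$ with $s_0<s\leq s_1$ has at least $\kappa_s$ fresh intervals.}

Discard the at most six of them for which $J^*\not\subset\{1,\dots,R\}$, and keep the largest class of positions modulo $7$. For large $s_0$, this leaves $m\geq\kappa_s/10$ fresh intervals $J_i$ with disjoint $J_i^*$. Take $\ell=\ell_s$.

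Each $J_i^*$ is covered by four intervals of level $s-1$, none of them heavy. Therefore
$$
G\geq mu_s^\alpha,\qquad v\leq4\Lambda mu_s .
$$
It follows that $v^\alpha\leq4\Lambda m^{-1/d}G$, which is at most $\eta G$ if $s_0$ is large. Since $\Lambda\geq2^d$, we also have
$$
\frac v\ell\leq4\Lambda\frac{u_s^{1/d}}{\ell_s}\,G\leq4\Lambda c_1^{1/d}2^{s_0}G,
$$
which is at most $\eta G$ if $c_1$ is small. Finally, \eqref{stop} fails at level $s-1$, so $u_s\geq\delta\Lambda^{-1}2^{-s}R^{1/\alpha}$. As $\kappa_s\geq2^{s\alpha}$, this gives $G\geq\frac1{10}(\delta/\Lambda)^\alpha R$.

\medskip
\noindent\textit{Case 2: Every level $s$ with $s_0<s\leq s_1$ has fewer than $\kappa_s$ fresh intervals.}

If a heavy interval of level $s$ is not fresh, then each of its points is within distance $4\ell_s$ of one heavy interval of level $s-1$. Iterating, we see that every heavy interval of level $s_1$ lies in the $4\ell_s$-neighborhood of a fresh interval of some level $s\in(s_0,s_1]$. For large $s_0$, the heavy intervals of level $s_1$ therefore have total length at most
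$$
\sum_{s>s_0}9\kappa_s\ell_s=9R\sum_{s>s_0}2^{-s/(2d)}\leq\frac R{100}.
$$
Arrange the intervals of level $s_1$ in disjoint groups of seven consecutive ones. At least $2^{s_1}/10$ of the groups contain no heavy interval. Let $J_1,\dots,J_m$ be the middle intervals of these groups, and take $\ell=\ell_{s_1}$.

Then $G\geq m\ell\geq R/10$, while $v\leq2^{s_1}u_{s_1}\leq\delta R^{1/\alpha}$. Hence $v^\alpha\leq\delta^\alpha R\leq\eta G$. Moreover, since $d\geq3$,
$$
\frac v\ell\leq\delta R^{\frac1{d-1}+\frac1{2d}}\leq\delta R\leq\eta G. \qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{density}]
A constant $\eta=\eta(d,p)$ will be fixed in Step 6. The constants $c$ and $C$ in Steps 1--5 do not depend on it. Let $c_1$ and $c_2$ be given by Lemma~\ref{selection}.

\medskip
\noindent\textit{Step 1: Set-up.}

Replace $R$ by the largest power of two not exceeding it, so that now $\frac12(\log n)^{4d}\leq R\leq n$. With $c_0=2^{-d}c_1$, it suffices to bound the $\PP_n$-probability of the event
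$$
\{x\in X,\ |X\cap B(x,R)|\leq c_1R^d\}.
$$
Let $\mathcal B$ be the intersection of this event with $\An$, with $\{|\CC|\leq n^{d+1}\}$, and with the event of Lemma~\ref{fewbad}. By \eqref{apriori} and Lemma~\ref{fewbad}, it is enough to show that $\PP(\mathcal B)\leq e^{-cR}\pi(n^d)$.

We call $\|y-x\|$ the \emph{radius} of a site $y$. Let $k(r)$ be the number of sites of $X$ of radius $r$. On $\mathcal B$, the connected set $X$ contains $x$ and has more than $c_1R^d$ sites, so it leaves $B(x,R)$. Thus $k(r)\geq1$ for $1\leq r\leq R$. Let $\ell$, $J_1,\dots,J_m$, $G$ and $v$ be given by Lemma~\ref{selection}. This choice and those below are made by some fixed rule.

\medskip
\noindent\textit{Step 2: Cut $X$ into pieces.}

Divide $J_i^*$ into seven intervals of length $\ell$, so that $J_i$ is the fourth. By averaging, there are radii $r_i^-$ in the second interval and $r_i^+$ in the sixth such that
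$$
k(r-1)+k(r)+k(r+1)\leq\frac{3k(J_i^*)}{\ell}\qquad\text{for }r=r_i^\pm .
$$
We call these $2m$ radii the \emph{cuts}. They divide $\Z$ into the \emph{regions}
$$
S_i=\{y:r_i^-\leq\|y-x\|\leq r_i^+\}\quad(1\leq i\leq m),\qquad S_0=\Z\setminus\bigcup_{i=1}^mS_i .
$$
Let $b_i$ be the number of lattice edges joining $X\cap S_i$ to $\Z\setminus S_i$. By the choice of the cuts,
\begin{equation}\label{cuts}
\sum_{i=0}^mb_i\leq\frac{12d\,v}{\ell}.
\end{equation}

A \emph{piece} is an $S_i$-cluster contained in $X$, for some $0\leq i\leq m$. Since $X$ is connected and meets several regions, every piece contains a site whose radius is within $1$ of a cut. In particular, every piece meets $B(x,R)$. A piece is \emph{long} if it also contains a site whose radius is at distance at least $\ell$ from every cut.

Let $U_i$ be the union of the long pieces in $S_i$, let $j_i$ be their number, and let $V_i=|U_i|$. Every site of $X$ with radius in $J_i$ belongs to $U_i$. Hence, for $1\leq i\leq m$,
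\begin{equation}\label{inner}
U_i\text{ has type }(j_i,V_i,b_i,\ell/2)\text{ in }S_i,\qquad V_i\geq k(J_i)\geq 1.
\end{equation}
Every site of $X$ whose radius lies in none of the $J_i^*$ belongs to $U_0$. Hence, when $X=\CC$,
\begin{equation}\label{outer}
U_0\text{ has type }(j_0,V_0,b_0)\text{ in }S_0,\qquad 0<n^d-v\leq V_0\leq n^{d+1}.
\end{equation}

\medskip
\noindent\textit{Step 3: There are few long pieces.}

Let $j=\sum_{i=0}^mj_i$. We claim that on $\mathcal B$, for large $n$,
\begin{equation}\label{fewpieces}
j\leq G\,R^{-1/(3d)}.
\end{equation}
To each cut $r$ we attach the two \emph{collars}
$$
\{y:2\leq\|y-x\|-r\leq\ell-1\},\qquad\{y:2\leq r-\|y-x\|\leq\ell-1\}.
$$
The $4m$ collars are disjoint. Each lies in a single region, and its radii lie in one of the $J_i^*$. Every long piece \emph{crosses} a collar, in the sense that it contains a path in the collar joining the smallest radius to the largest. Such a path has at least $\ell-2$ sites, so
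\begin{equation}\label{first}
j\leq\frac{2v}{\ell}.
\end{equation}

A second bound comes from the blocks. A \emph{layer} is the family of blocks whose indices $z$ have a given norm $\|z\|\geq1$. Any two blocks of a layer are joined by a chain of adjacent blocks of that layer. Since $\ell$ is much larger than $K$, each collar contains at least $\ell/(2K)$ layers together with the enlargements of their blocks.

Consider such a layer and a piece $P$ crossing the collar, so that $P$ meets the layer. Suppose that $P$ meets a good block $Q$ of the layer. As $P$ leaves $Q^+$, and $Q^+$ lies in the same region as $P$, the piece $P$ contains the unique $Q^+$-cluster of diameter at least $K/2$. Consequently $P$ meets all blocks adjacent to $Q$, and no other piece crossing the collar meets $Q$. If $P$ meets no bad block of the layer, it follows that $P$ meets every block of the layer and is the only piece crossing the collar.

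So if two or more pieces cross a collar, each of them meets a bad block in each of these layers. A block meets at most $K^d$ pieces, and on $\mathcal B$ at most $R^{d-1}$ of the blocks in question are bad. Summing over the collars, we obtain
\begin{equation}\label{second}
j\leq4m+\frac{2K^{d+1}R^{d-1}}{\ell}.
\end{equation}
We combine \eqref{first} and \eqref{second} using $\min\{s,t\}\leq s^\alpha t^{1/d}$. Since $m\leq G/\ell$, $v^\alpha\leq G$ and $\ell\geq R^{1-1/(2d)}$, this gives
$$
j\leq4m+\frac{2v^\alpha K^2R^{1-1/d}}{\ell}\leq\frac{4G}{\ell}+2GK^2R^{-1/(2d)}.
$$
As $K\leq(\log R)^2+2$, the claim \eqref{fewpieces} follows.

\medskip
\noindent\textit{Step 4: The case $X=\CC$.}

Let the \emph{record} of a configuration in $\mathcal B$ be the list of the following data: $\ell$, $m$, $v$, the intervals $J_i$, the numbers $k(J_i)$, the cuts, and the numbers $j_i,V_i,b_i$. When $X=\II$, we omit $V_0$. The record determines the regions and the numbers $G$ and $j$. Fix a record $\rho$, and let $\mathcal B_\rho$ be the corresponding part of $\mathcal B$.

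On $\mathcal B_\rho$, each region contains a set of the type given in \eqref{inner} or \eqref{outer}. These $m+1$ events depend on disjoint sets of edges, so they are independent. By Lemma~\ref{pieces} and \eqref{Gv},
$$
\PP(\mathcal B_\rho)\leq q(V_0)\exp\Big(-cG+C\sum_{i=0}^mb_i+Cj\log n\Big).
$$
By \eqref{outer} and \eqref{penal}, $q(V_0)\leq\pi(n^d-v)\leq e^{Cv^\alpha}\pi(n^d)$. Together with \eqref{cuts}, this gives
\begin{equation}\label{record}
\PP(\mathcal B_\rho)\leq\pi(n^d)\exp\Big(-cG+Cv^\alpha+C\frac v\ell+Cj\log n\Big).
\end{equation}

\medskip
\noindent\textit{Step 5: The case $X=\II$.}

We show that \eqref{record} holds in this case too. Fix a record $\rho$. Let $T$ be the set of lattice edges joining an infinite $S_0$-cluster to $\Z\setminus S_0$. It is determined by the edges in $S_0$. For $U\subset\Z\setminus S_0$, let $\mathcal E_U$ be the event that
\begin{itemize}
\item $|T|\leq b_0$, and the origin does not belong to an infinite $S_0$-cluster;
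\item at least $n^d$ sites can be reached from the origin by open paths that use no edge of $T$ and no site of $U$.
\end{itemize}
Then $\mathcal E_U\subset\mathcal E_\emptyset$, and $\mathcal E_U$ does not depend on the edges with an endpoint in $U$.

Suppose that $\mathcal E_\emptyset$ occurs and all edges of $T$ are closed. Then $\CC$ meets no infinite $S_0$-cluster. Since $\Z\setminus S_0$ is finite, $\CC$ is finite, and so $\An$ occurs. Given the edges in $S_0$, the event $\mathcal E_\emptyset$ is independent of the states of the edges of $T$. Therefore
\begin{equation}\label{wall}
\PP(\mathcal E_U)\leq\PP(\mathcal E_\emptyset)\leq(1-p)^{-b_0}\pi(n^d).
\end{equation}

On $\mathcal B_\rho$, the event $\mathcal E_U$ occurs with $U=U_1\cup\dots\cup U_m$. Indeed, $U\subset\II$ and every edge of $T$ has an endpoint in $\II\cap S_0$, whereas $\CC$ is disjoint from $\II$. For fixed sets $U_i\subset S_i$, the event $\mathcal E_U$ and the $m$ events in \eqref{inner} depend on disjoint sets of edges. Hence
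$$
\PP(\mathcal B_\rho)\leq\sum_{U_1,\dots,U_m}\PP(\mathcal E_U)\prod_{i=1}^m\PP\big(U_i\text{ has type }(j_i,V_i,b_i,\ell/2)\text{ in }S_i\big).
$$
Now \eqref{wall}, Lemma~\ref{pieces} and \eqref{cuts} yield \eqref{record}.

\medskip
\noindent\textit{Step 6: Sum over the records.}

With $c$ and $C$ as in \eqref{record}, choose $\eta<1$ so that $2C\eta\leq c/4$. By \eqref{fewpieces} and $R\geq\frac12(\log n)^{4d}$, we have $j\log n\leq2G(\log n)^{-1/3}$. For large $n$, \eqref{record} and \eqref{selected} therefore give
$$
\PP(\mathcal B_\rho)\leq\pi(n^d)\,e^{-cG/2}\leq\pi(n^d)\,e^{-cc_2R/4}\,e^{-cm\sqrt R/4}.
$$
Here we used $G\geq c_2R$ and $G\geq m\ell\geq m\sqrt R$.

A record with a given $m$ consists of at most $Cm$ nonnegative integers, each at most $n^{d+1}$. So there are at most $n^{Cm}$ such records. Since $\sqrt R/\log n\to\infty$,
$$
\PP(\mathcal B)\leq\pi(n^d)\,e^{-cc_2R/4}\sum_{m\geq1}n^{Cm}e^{-cm\sqrt R/4}\leq\pi(n^d)\,e^{-cc_2R/4}
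$$
for large $n$. This proves the theorem.
\end{proof}

\section{Stability in the Hausdorff distance}\label{sechausdorff}
We now combine Theorem~\ref{density} with \eqref{cerf}.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $R=\lfloor\e n/4\rfloor$, and let $\delta>0$ be small depending on $d$, $p$ and $\e$.

\medskip
\noindent\textit{Step 1: Set-up.}

By \eqref{cerf}, \eqref{apriori}, Theorem~\ref{density}, Lemma~\ref{fewbad} and a union bound, the following hold with $\PP_n$-probability at least $1-e^{-c\e n}$ for large $n$:
\begin{enumerate}
\item $|\CC_n\,\Delta\,(W+a)|<\delta$ for some $a\in\R$, and $|\CC|\leq n^{d+1}$;
\item $|X\cap B(x,R)|>c_0R^d$ for $X\in\{\CC,\II\}$ and every $x\in X\cap B(0,2n^{d+1})$;
\item for every $x\in B(0,2n^{d+1})$, at most $(2R)^{d-1}$ of the blocks $Q$ associated with $(x,2R)$ are bad and satisfy $Q^+\subset B(x,2R)$.
\end{enumerate}
We show that these properties imply \eqref{conclusion}. If $\delta<|W|$, then $W+a$ meets $\CC_n$. So (2) and (3) apply to all sites of $\CC$ and all sites of $n(W+a)$.

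\medskip
\noindent\textit{Step 2: The cluster $\CC$ is Hausdorff close to the crystal.}

Suppose that $x\in\CC$ and $\dist(x/n,W+a)>\e$. The unit cubes centered at the sites of $\CC\cap B(x,R)$ then lie in $n(\CC_n\setminus(W+a))$. By (1), $|\CC\cap B(x,R)|\leq\delta n^d$, which contradicts (2) for small $\delta$.

Conversely, let $y\in W+a$. By convexity, the points of $W+a$ within distance $\e/2$ of $y$ have volume at least $c\e^d>\delta$. One of them therefore lies in $\CC_n$, and
$$
\dist(y,\CC/n)\leq\frac\e2+\frac{\lambda_n}{n}\leq\e .
$$

\medskip
\noindent\textit{Step 3: The cluster $\II$ stays out of the crystal.}

Suppose that $x\in\II$ and $x/n\in W^-_\e+a$. We count the sites $y\in\II\cap B(x,R)$.

If $\dist(y,\CC)>\lambda_n$, then the open unit cube centered at $y$ lies in $n((W+a)\setminus\CC_n)$. There are at most $\delta n^d$ such sites.

If $\dist(y,\CC)\leq\lambda_n$, let $Q$ be the block associated with $(x,2R)$ that contains $y$. For large $n$ we have $Q^+\subset B(x,2R)$ and $\lambda_n\leq K/4$. Both $\II$ and $\CC$ come within distance $K/4$ of $Q$, and both leave $Q^+$. They thus contain two distinct $Q^+$-clusters of diameter at least $K/2$, so $Q$ is bad. By (3), there are at most $K^d(2R)^{d-1}=o(n^d)$ such sites.

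Altogether $|\II\cap B(x,R)|\leq2\delta n^d$, which contradicts (2) for small $\delta$. This proves \eqref{conclusion}.

\medskip
\noindent\textit{Step 4: Sharpness.}

Let $w$ be the width of $W$ in the direction $e_1$, and let $L=\lceil5\e n\rceil$. Consider the finite connected sets $S\ni0$ such that $|S|\geq n^d$ and $\hd(S/n,W+a)\leq\e$ for some $a$. By \eqref{conclusion}, $\CC$ is such a set with $\PP_n$-probability at least $1/2$.

Let $y$ be the lexicographically largest site of $S$, and put
$$
S'=S\cup\{y+e_1,\dots,y+Le_1\}.
$$
The map $S\mapsto S'$ is injective. The added segment is joined to $S$ by exactly one lattice edge, so $\PP(\CC=S')\geq e^{-CL}\PP(\CC=S)$. The width of $S/n$ in the direction $e_1$ is at least $w-2\e$, so that of $S'/n$ is at least $w+3\e$. Hence $S'/n$ has Hausdorff distance at least $3\e/2$ from every translate of $W$. Summing over $S$ gives \eqref{sharp}.
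\end{proof}

\section{The remaining clusters}\label{secothers}
A finite cluster can affect the event $\An$ only if it is adjacent to both $\CC$ and $\II$. In that case, opening a single edge attaches it to either one, and Theorem~\ref{main} applies.

\begin{proof}[Proof of Corollary~\ref{others}]
\noindent\textit{Step 1: Clusters that are not adjacent to both $\CC$ and $\II$.}

Fix a finite connected set $D$ with $0\notin D$. Let $F_D$ be the event that the $(\Z\setminus D)$-cluster of the origin is finite and has at least $n^d$ sites, and that $D$ is not adjacent both to this cluster and to an infinite $(\Z\setminus D)$-cluster. Whatever the states of the edges with an endpoint in $D$, the event $F_D$ implies $\An$. It is also independent of those edges. Thus
$$
\PP_n(D\text{ is an open cluster not adjacent to both }\CC\text{ and }\II)\leq\PP(D\text{ is an open cluster}).
$$
We sum over the sets $D$ that meet $B(0,n^2)$ and have diameter greater than $C\log n$. By \eqref{radius}, the sum tends to zero if $C$ is large.

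\medskip
\noindent\textit{Step 2: Clusters that are adjacent to both.}

By \eqref{apriori}, \eqref{radius} and \eqref{volume}, with $\PP_n$-probability tending to one we have $|\CC|\leq n^{d+1}$, and every finite cluster adjacent to $\CC$ lies in $B(0,2n^{d+1}-1)$.

Let $\mathcal N$ be the set of configurations in $\An$ for which \eqref{conclusion}, with $\e/3$ in place of $\e$, fails for every $a$. By Theorem~\ref{main}, $\PP(\mathcal N)\leq e^{-c\e n}\pi(n^d)$. The configurations that can be brought into $\mathcal N$ by opening at most one edge of $B(0,2n^{d+1})$ thus have probability at most $n^Ce^{-c\e n}\pi(n^d)$. We discard them, and fix $a$ satisfying \eqref{conclusion} with $\e/3$.

Let $D$ be a finite cluster adjacent to both $\CC$ and $\II$. Open one edge joining $D$ to $\CC$ or to $\II$. The new configuration lies in $\An$, so it satisfies \eqref{conclusion} with $\e/3$ and some $a'$. The cluster of the origin has not shrunk. Hence $W+a$ lies in the closed $2\e/3$-neighborhood of $W+a'$, and comparing extreme coordinates gives $\|a-a'\|\leq2\e/3$.

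Joining $D$ to $\CC$ therefore shows that $D/n$ lies within distance $\e$ of $W+a$. Joining $D$ to $\II$ shows that $D/n$ does not meet $W^-_\e+a$. So $D/n$ lies within distance $\e$ of $\partial W+a$.
\end{proof}

\end{document}
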